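\documentclass[10pt]{article}

\usepackage{mathptmx,amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\theoremstyle{remark}
\newtheorem{rem}{Remark}

\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Comm}{Comm}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\obs}{obs}
\DeclareMathOperator{\Alt}{Alt}

\newcommand{\innp}[1]{\left< #1 \right>}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\set}[1]{\left\{#1\right\}}

\newcommand{\Hy}{\mathbf{H}}
\newcommand{\N}{\mathbf{N}}
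\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{\textbf{Galois conjugacy and isospectrality of \\ complex hyperbolic manifolds}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent For every $n \geq 2$, we construct smooth projective varieties uniformized by complex hyperbolic $n$--space whose Galois conjugates are all strongly isospectral and length isospectral, but fall into arbitrarily many commensurability classes. Thus the spectrum, the integral cohomology, and the profinite completion of the fundamental group, even taken together, do not determine a closed negatively curved locally symmetric manifold up to finite covers. We also show that the integrally Gassman equivalent surfaces of Arapura, Katz, McReynolds, and Solapurkar can be chosen inside one Galois orbit. This gives arbitrarily many isospectral surfaces which are isomorphic as schemes, have isomorphic integral Hodge structures and Chow motives, and have pairwise non-isomorphic fundamental groups.
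\end{abstract}

\section{Introduction}

Our aim in this article is to construct manifolds whose spectral, cohomological, and profinite invariants all agree, although the manifolds have no finite cover in common. Two finite index subgroups $\Delta_1,\Delta_2$ of a group $\Gamma$ are called \textbf{$\Z$--equivalent} when the permutation modules $\Z[\Gamma/\Delta_1]$ and $\Z[\Gamma/\Delta_2]$ are isomorphic. Building on Sunada \cite{Sunada}, Scott \cite{Scott}, and D.~Prasad \cite{Prasad}, Arapura--Katz--McReynolds--Solapurkar \cite{AKMS} used this relation to produce large families of non-isometric real and complex hyperbolic manifolds with equal spectra and isomorphic integral cohomology. Their method has two built-in limitations. The manifolds it produces are always commensurable. Moreover, its isomorphisms are sums of transfer maps, and so they carry no information about cup products or about non-abelian quotients of the fundamental group.

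We will overcome both limitations in the complex hyperbolic setting by means of Galois conjugation. Given a smooth projective complex variety $X$ and $\tau \in \Aut(\C)$, the \textbf{conjugate} $X^\tau$ is obtained by applying $\tau$ to the equations of $X$. As abstract schemes, $X$ and $X^\tau$ are isomorphic. However, Serre \cite{Serre} showed that they need not be homeomorphic, and there is no general relation between their metric invariants.

\subsection{Differential geometric examples}

By a \textbf{ball quotient}, we mean a projective variety $\Gamma \backslash \Hy_\C^n$, where $\Gamma \leq \PU(n,1)$ is a torsion free cocompact lattice. We give it the metric of holomorphic sectional curvature $-1$. For a ball quotient $X$, we write $\mathcal{E}_k(X)$ for the spectrum of the Laplacian on $k$--forms and $\mathcal{L}_p(X)$ for the set of lengths of primitive closed geodesics, both with multiplicities. Two ball quotients are \textbf{strongly isospectral} if all of their spectra $\mathcal{E}_k$ agree, \textbf{length isospectral} if their spectra $\mathcal{L}_p$ agree, and \textbf{commensurable} if they have isometric finite covers. Our main result is the following.

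\begin{thm}\label{T:Main}
For each $n \geq 2$ and $j \in \N$, there is a ball quotient $X$ of dimension $n$ with the following properties:
\begin{itemize}
\item[(1)] $\mathcal{E}_k(X^\tau) = \mathcal{E}_k(X)$ for all $k$ and all $\tau \in \Aut(\C)$.
\item[(2)] $\mathcal{L}_p(X^\tau) = \mathcal{L}_p(X)$ for all $\tau \in \Aut(\C)$.
\item[(3)] The ball quotients $X^\tau$ lie in at least $j$ commensurability classes.
\end{itemize}
\end{thm}

Writing out some of the invariants that conjugation preserves, we obtain a non-commensurable counterpart of \cite[Cor 1.3]{AKMS} in every dimension $n \geq 2$.

\begin{cor}\label{C:Main}
For each $n \geq 2$ and $j \in \N$, there exist pairwise non-commensurable, closed complex hyperbolic $n$--manifolds $X_1,\dots,X_j$ such that for all $i,i'$:
\begin{itemize}
\item[(1)] $X_i$ and $X_{i'}$ are strongly isospectral and length isospectral.
\item[(2)] $H^k(X_i,\Z) \cong H^k(X_{i'},\Z)$ for all $k$, and $H^*(X_i,\widehat{\Z}) \cong H^*(X_{i'},\widehat{\Z})$ as graded rings.
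\item[(3)] $\pi_1(X_i)$ and $\pi_1(X_{i'})$ have isomorphic profinite completions.
\item[(4)] $X_i$ and $X_{i'}$ are isomorphic as schemes. In particular, their Chow rings are isomorphic.
\end{itemize}
\end{cor}

Reid \cite{Reid} proved that isospectral arithmetic hyperbolic $2$-- and $3$--manifolds are commensurable; see Katz--McReynolds \cite{KM} for recent work on the spectral rigidity of congruence manifolds. Prasad--Rapinchuk \cite{PR} extended Reid's theorem to arithmetic real hyperbolic manifolds of dimension not congruent to $1$ modulo $4$. For groups of type $A_n$ with $n \geq 2$, $D_{2n+1}$, and $E_6$, they also constructed non-commensurable manifolds whose geodesic lengths agree up to rational multiples. Lubotzky--Samuels--Vishne \cite{LSV} found non-commensurable isospectral quotients of the symmetric spaces of $\PGL(d,\R)$ and $\PGL(d,\C)$ for $d \geq 3$. In both constructions, one changes the local invariants of an algebraic group at some finite primes. In another direction, Milne--Suh \cite{MS} obtained non-homeomorphic conjugate Shimura varieties, and Stover \cite{Stover} used conjugate ball quotients to show that lattices in $\PU(n,1)$ need not be determined by their profinite completions.

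Our source of isospectrality is a unitary version of the one in \cite{LSV} and \cite{PR}, and we verify it with the trace formula of Kottwitz \cite{K86,K88}. The new point in Theorem \ref{T:Main} is that the change of local invariants can be carried out by an automorphism of $\C$. This is what yields parts (2), (3), and (4) of Corollary \ref{C:Main}. Such conclusions do not follow from a comparison of spectra. Indeed, strongly isospectral manifolds can have different torsion in homology \cite{BP}, and comparing torsion across inner forms is a delicate problem already for hyperbolic $3$--manifolds \cite{CV}.

\subsection{Algebro-geometric results}

Our second result shows that conjugation can be combined with $\Z$--equivalence itself. Recall that a group is \textbf{large} if some subgroup of finite index maps onto the free group of rank two.

\begin{thm}\label{T:Gassman}
Let $Y$ be a non-arithmetic ball quotient of dimension at least $2$ with large fundamental group. For each $j \in \N$, there are connected finite \'etale covers $Y_1,\dots,Y_j$ of $Y$ such that:
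\begin{itemize}
\item[(1)] The varieties $Y_i$ are pairwise conjugate.
\item[(2)] The subgroups $\pi_1(Y_i) \leq \pi_1(Y)$ are pairwise $\Z$--equivalent.
\item[(3)] No two of the groups $\pi_1(Y_i)$ are isomorphic.
\end{itemize}
\end{thm}

In dimension $2$, these are the hypotheses of \cite[Cor 1.3]{AKMS}, and they are satisfied by some of the surfaces of Deligne--Mostow \cite{DM}; see \cite[\S 4.2]{AKMS}. Ball quotients of dimension at least $2$ are rigid \cite{CalVes}, and hence defined over $\overline{\Q}$. Applying \cite{Sunada} and \cite[Thm 1.4]{AKMS} to the covers in Theorem \ref{T:Gassman}, we obtain a strengthening of \cite[Thm 1.5]{AKMS}.

\begin{cor}\label{C:Gassman}
For each $j \in \N$, some $\Gal(\overline{\Q}/\Q)$--orbit of smooth projective surfaces contains ball quotients $Y_1,\dots,Y_j$ such that:
\begin{itemize}
\item[(1)] They are strongly isospectral and length isospectral.
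\item[(2)] Their integral Hodge structures and their effective Chow motives are isomorphic.
\item[(3)] Their fundamental groups are pairwise non-isomorphic, non-arithmetic lattices with isomorphic profinite completions.
\end{itemize}
\end{cor}

\begin{rem}
We have not been able to merge the two theorems. Specifically, we do not know whether the non-commensurable varieties of Corollary \ref{C:Main} have isomorphic Hodge structures or motives. Our methods also leave open whether isospectral non-arithmetic real hyperbolic $2$-- and $3$--manifolds must be commensurable.
\end{rem}

\section{Preliminaries}\label{S:Prelim}

We begin with two standard facts. The first one reduces Corollary \ref{C:Main} to Theorem \ref{T:Main}.

\begin{lemma}\label{L:Conj}
Let $X$ be a smooth, connected, projective complex variety and $\tau \in \Aut(\C)$. Then $\pi_1(X)$ and $\pi_1(X^\tau)$ have isomorphic profinite completions, $H^*(X,\widehat{\Z}) \cong H^*(X^\tau,\widehat{\Z})$ as graded rings, and $H^k(X,\Z) \cong H^k(X^\tau,\Z)$ for all $k$.
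\end{lemma}

\begin{proof}
The projection $X^\tau \to X$ is an isomorphism of schemes. It therefore identifies \'etale fundamental groups and \'etale cohomology rings with coefficients in $\Z/m\Z$, compatibly in $m$. The comparison theorems give the first two claims. The third follows because $H^k(X,\widehat{\Z}) = H^k(X,\Z) \otimes \widehat{\Z}$, and a finitely generated abelian group is determined by its profinite completion.
\end{proof}

A torsion free lattice in $\SU(n,1)$ meets the center trivially, and we identify it with its image in $\PU(n,1)$. Two cocompact lattices $\Gamma,\Gamma' \leq \SU(n,1)$ are \textbf{representation equivalent} if $L^2(\Gamma \backslash \SU(n,1))$ and $L^2(\Gamma' \backslash \SU(n,1))$ are isomorphic unitary representations. By linear independence of characters, this happens precisely when every function in $C_c^\infty(\SU(n,1))$ has the same trace on the two spaces.

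\begin{lemma}\label{L:RepEq}
If $\Gamma,\Gamma' \leq \SU(n,1)$ are torsion free, cocompact, and representation equivalent, then the associated ball quotients are strongly isospectral and length isospectral.
\end{lemma}

\begin{proof}
Let $\mathfrak{p}$ be the tangent space at a point of $\Hy_\C^n$. The $L^2$ $k$--forms on $\Gamma \backslash \Hy_\C^n$ are the vectors in $L^2(\Gamma \backslash \SU(n,1)) \otimes \Lambda^k \mathfrak{p}^*$ fixed by the stabilizer of that point, and the Laplacian acts through the Casimir element. Hence the spectra $\mathcal{E}_k$ agree.

For $1 \neq \gamma \in \Gamma$, let $\ell_0(\gamma)$ be the length of the underlying primitive geodesic. The centralizer of $\gamma$ in $\SU(n,1)$ is the product of $\R$ with a compact group. If we give the latter volume one, then the orbital integral of $\gamma$ occurs in the Selberg trace formula with coefficient $\ell_0(\gamma)$. Test functions separate the conjugacy classes of $\SU(n,1)$ that meet $\Gamma \cup \Gamma'$, since these are closed and form a locally finite family. Thus, for each $\ell > 0$, the sum of $\ell_0(\gamma)$ over the conjugacy classes of translation length $\ell$ is the same for $\Gamma$ and $\Gamma'$. Induction over the discrete set of lengths shows that the spectra $\mathcal{L}_p$ agree.
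\end{proof}

We next describe the lattices that we will use. Set $d = n+1 \geq 3$, and let $G_0$ be the special unitary group scheme over $\Z$ of the hermitian form $\sum_a x_a\overline{x_{d+1-a}}$ on $\Z[\sqrt{-1}]^d$. Over $\Q$, this group is quasi-split and simply connected. Let $F \neq \Q$ be a totally real Galois extension of $\Q$ with ring of integers $\mathcal{O}_F$, adele ring $\A$, and finite adele ring $\A_f$. We set $G^* = G_0 \times F$ and denote its adjoint group by $G^*_\ad$.

An \textbf{inner form} of $G^*$ is an $F$--group $G$ together with an isomorphism $\psi\colon G^* \to G$ over $\overline{F}$ such that $\psi^{-1}\sigma(\psi)$ is an inner automorphism for every $\sigma \in \Gal(\overline{F}/F)$. An isomorphism between inner forms $(G,\psi)$ and $(G',\psi')$, over $F$ or one of its completions, is called \textbf{inner} if it differs from $\psi'\psi^{-1}$ by an inner automorphism over the algebraic closure. An isomorphism over a ring of adeles is inner if all of its components are. Up to inner isomorphism, inner forms are classified by $H^1(F,G^*_\ad)$, and similarly over each completion $F_v$. At a real place, the classes correspond bijectively to the groups $\SU(a,d-a)$ with $a \geq d-a$.

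Let $T$ be a finite, non-empty set of rational primes that split completely in $F(\sqrt{-1})$, and let $S$ be the set of places of $F$ above $T$. We regard the elements of $S$ as embeddings $w\colon F \to \Q_p$. For each $p \in T$, we fix an isomorphism $G_0 \times \Q_p \cong \SL_d$. For $w \in S$, the inner forms over $F_w$ are then the groups $\SL_1(D)$, where $D$ is a central simple $\Q_p$--algebra of degree $d$. The Hasse invariant of $D$ identifies $H^1(F_w,G^*_\ad)$ with $\frac{1}{d}\Z/\Z$.

Given an embedding $\iota\colon F \to \R$ and a function $\eps\colon S \to \set{\pm 1}$, we say that an inner form $G$ has \textbf{type $(\iota,\eps)$} if:
\begin{itemize}
\item[(a)] $G$ is $\SU(n,1)$ at $\iota$ and is compact at every other real place.
\item[(b)] $G$ has Hasse invariant $\eps(w)/d$ at each $w \in S$.
\item[(c)] The class of $G$ is trivial at every finite place outside $S$.
\end{itemize}
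The algebras in (b) are division algebras, and so $G(F_w)$ is compact for $w \in S$. Let $\A_f^S$ be the ring of finite adeles away from $S$. By (c), together with Lang's theorem at almost all places, there is an inner isomorphism $\phi\colon G^* \times \A_f^S \to G \times \A_f^S$. Noting that $3 \notin T$, we set
\[ K^S = \Big\{ x \in \prod_{q \notin T} G_0(\mathcal{O}_F \otimes \Z_q) ~:~ x \equiv 1 \bmod 3 \Big\}. \]
This is a compact open subgroup of $G^*(\A_f^S)$. It is stable under $\Gal(F/\Q)$, and its factor at $3$ is torsion free. A \textbf{lattice of type $(\iota,\eps)$} is any group of the form
\[ \Gamma = G(F) \cap K, \qquad K = \phi(K^S) \times \prod_{w \in S} G(F_w), \]
with $G$ and $\phi$ as above. We fix a structure of inner form of $G_0 \times \R$ on $\SU(n,1)$, and embed $\Gamma$ in $\SU(n,1)$ through an inner isomorphism at $\iota$. As $G$ is anisotropic, $\Gamma$ is a torsion free cocompact lattice. We emphasize that every choice of $\phi$ is allowed, since we will not be able to control $\phi$ after conjugating.

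\section{Isospectrality of inner forms}

The goal of this section is to show that the spectrum sees neither $\eps$ nor $\phi$. Independence of $\phi$ is in the spirit of Vign\'eras \cite{Vigneras}, and independence of $\eps$ is in the spirit of \cite{LSV}.

\begin{prop}\label{P:Iso}
If $\Gamma$ and $\Gamma'$ are lattices of types $(\iota,\eps)$ and $(\iota,\eps')$, then they are representation equivalent.
\end{prop}

We will use the following form of the trace formula, which is due to Kottwitz \cite[\S 6, \S 9]{K86}. The assumption on Tamagawa numbers made there is proved in \cite{K88}. Our statement incorporates the simplifications that occur because $G^*$ is semisimple and simply connected.

\begin{thm}\label{T:Kottwitz}
Let $(G,\psi)$ be an anisotropic inner form of $G^*$ and let $f = \prod_v f_v \in C_c^\infty(G(\A))$. Then
\begin{equation}\label{E:Trace}
\Tr\big(f \mid L^2(G(F)\backslash G(\A))\big) = \sum_{\gamma_0} \sum_{\kappa} \sum_{\gamma} \innp{\obs(\gamma),\kappa} \prod_v e(I_{\gamma_v})\, O_{\gamma_v}(f_v),
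\end{equation}
and only finitely many terms are nonzero.
\end{thm}

The notation is as follows.
\begin{itemize}
\item The element $\gamma_0$ runs over the stable conjugacy classes of elliptic semisimple elements in $G^*(F)$. Its centralizer $I_0$ is connected and reductive, with dual group $\widehat{I}_0$.
\item The element $\kappa$ runs over the finite group $Z(\widehat{I}_0)^{\Gal(\overline{F}/F)}$, and $\obs(\gamma)$ is a character of this group.
\item The element $\gamma = (\gamma_v)$ runs over the conjugacy classes in $G(\A)$ that are conjugate to $\psi(\gamma_0)$ under $G(\A \otimes_F \overline{F})$.
\item The group $I_{\gamma_v}$ is the centralizer of $\gamma_v$, the sign $e(I_{\gamma_v})$ depends only on its $F_v$--isomorphism class, and $O_{\gamma_v}$ is the orbital integral.
\item All measures are Tamagawa measures. Up to factors that depend only on $G^*$ and $I_0$, the local measures are defined by invariant forms of top degree on $G^*$ and $I_0$, transported to $G$ and $I_{\gamma_v}$ by inner twisting.
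\end{itemize}
We also need to know how $\obs(\gamma)$ varies at a finite place $v$; see \cite[Thm 1.2, \S 6]{K86}. Since $H^1(F_v,G)$ is trivial, the conjugacy classes in the stable class of $\gamma_v$ are indexed by $H^1(F_v,I_{\gamma_v})$. This set is canonically the character group of $\pi_0\big(Z(\widehat{I}_0)^{\Gal(\overline{F}_v/F_v)}\big)$. Replacing $\gamma_v$ by the class indexed by $x$ multiplies $\innp{\obs(\gamma),\kappa}$ by $\innp{x,\kappa}$.

The next lemma is a simple case of the use of Euler--Poincar\'e functions in \cite{K88}.

\begin{lemma}\label{L:Kappa}
Suppose that $G$ has type $(\iota,\eps)$ and that $f_w$ is the constant function $1$ for some $w \in S$. Then the innermost sum in \eqref{E:Trace} vanishes for every $\kappa \neq 1$.
\end{lemma}

\begin{proof}
Fix a class $\gamma$ in the sum, and vary only its component at $w$. We have $G(F_w) = \SL_1(D)$ for a division algebra $D$. Stably conjugate elements of this group have the same reduced characteristic polynomial, and so are conjugate under $D^\times$ by the Skolem--Noether theorem. Conjugation by an element of $D^\times$ preserves $f_w$, identifies centralizers, and respects the measures. Hence $e(I_{\gamma_w})O_{\gamma_w}(f_w)$ is constant on the stable class, and the sum over this component is a multiple of
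\begin{equation}\label{E:CharSum}
\sum_{x \in H^1(F_w,I_{\gamma_w})} \innp{x,\kappa}.
\end{equation}
As $G(F_w)$ is compact, the center of $I_{\gamma_w}$ is anisotropic. Therefore $Z(\widehat{I}_0)^{\Gal(\overline{F}_w/F_w)}$ is finite and is its own group of components. Now $\kappa$ is a non-trivial element of this group and $x$ runs over all of its characters, so \eqref{E:CharSum} is zero.
\end{proof}

For $\kappa = 1$, the innermost sum in \eqref{E:Trace} is the product over all places of the stable orbital integrals
\[ SO_{\gamma_0}(f_v) = \sum_{\gamma_v} e(I_{\gamma_v})\,O_{\gamma_v}(f_v), \]
where $\gamma_v$ runs over the conjugacy classes in $G(F_v)$ that are conjugate to $\psi(\gamma_0)$ over $\overline{F}_v$. At almost all places, only one class contributes \cite[Prop 7.1]{K86}.

\begin{lemma}\label{L:Opposite}
For $w \in S$, the volume of $G(F_w)$ and the numbers $SO_{\gamma_0}(1)$ are the same for the Hasse invariants $1/d$ and $-1/d$.
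\end{lemma}

\begin{proof}
If $D$ has invariant $1/d$, then $D^{\mathrm{op}}$ has invariant $-1/d$. The identity map of the underlying vector space restricts to an anti-isomorphism $\SL_1(D) \to \SL_1(D^{\mathrm{op}})$ of algebraic groups over $F_w$. It preserves reduced characteristic polynomials, and so matches the conjugacy classes in the two stable orbital integrals. Matching elements have anti-isomorphic, hence isomorphic, centralizers, and so their signs agree. Over $\overline{F}_w$, the inner twistings turn our map and its restriction to a centralizer into anti-automorphisms of $G^*$ and $I_0$. An anti-automorphism of a connected reductive group multiplies an invariant form of top degree by $\pm 1$. Thus the measures correspond as well.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:Iso}]
Let $(G,\phi,K)$ and $(G',\phi',K')$ be the data defining $\Gamma$ and $\Gamma'$. Given $h \in C_c^\infty(\SU(n,1))$, let $f$ be the product of $h$ at $\iota$, the constant function $1$ at the other real places, and the characteristic function of $K$. We define $f'$ on $G'(\A)$ in the same way.

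At every place $v \notin S$, there is an inner isomorphism $G \times F_v \to G' \times F_v$ carrying $f_v$ to $f_v'$. At the finite places, it is given by $\phi'\phi^{-1}$. An inner isomorphism respects stable classes, signs, and measures, and so $SO_{\gamma_0}(f_v) = SO_{\gamma_0}(f_v')$. The same equality holds for $v \in S$ by Lemma \ref{L:Opposite}. It now follows from Theorem \ref{T:Kottwitz} and Lemma \ref{L:Kappa} that $f$ and $f'$ have the same trace.

Let $L$ be the product of $K$ with the compact groups $G(F_v)$ for the real places $v \neq \iota$. Strong approximation gives $G(F) \backslash G(\A)/L = \Gamma \backslash \SU(n,1)$. Consequently,
\[ \Tr\big(f \mid L^2(G(F)\backslash G(\A))\big) = \mathrm{Vol}(L)\, \Tr\big(h \mid L^2(\Gamma\backslash \SU(n,1))\big), \]
and likewise for $G'$. The volumes agree, by the inner isomorphisms outside $S$ and by Lemma \ref{L:Opposite} at $S$. Hence $h$ has the same trace for $\Gamma$ and $\Gamma'$.
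\end{proof}

\section{Proof of Theorem \ref{T:Main}}

Conjugating a ball quotient moves the place $\iota$ and leaves the finite places alone. Because $F$ is Galois over $\Q$, an automorphism of $F$ moves $\iota$ back, at the price of permuting $S$. The net effect is a permutation of the signs $\eps(w)$. We will see that this changes the commensurability class, whereas by Proposition \ref{P:Iso} it does not change the spectrum.

\subsection{Algebraic construction}

Given $j$, choose an odd integer $r \geq \max\set{j,3}$ and a Galois extension $F/\Q$ of degree $r$. For example, we can take a subfield of the $q$th cyclotomic field for a prime $q \equiv 1 \bmod r$. Since $r$ is odd, $F$ is totally real. Fix an embedding $\iota\colon F \to \R$, two distinct primes $p,p'$ that split completely in $F(\sqrt{-1})$, and an embedding $w_0\colon F \to \Q_p$. For $T = \set{p}$ or $T = \set{p,p'}$, define
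\[ \eps(w) = \begin{cases} -1, & w = w_0, \\ 1, & w \in S,~w \neq w_0. \end{cases} \]

\begin{lemma}\label{L:Exist}
For at least one of the two choices of $T$, there is an inner form of type $(\iota,\eps)$.
\end{lemma}

\begin{proof}
The dual group of $G^*_\ad$ is $\SL(d,\C)$, and $\Gal(\overline{F}/F)$ acts on its center $\mu_d$ through $\Gal(F(\sqrt{-1})/F)$ by inversion. By \cite[Prop 2.6]{K86}, we therefore have an exact sequence of pointed sets
\[ H^1(F,G^*_\ad) \longrightarrow \bigoplus_v H^1(F_v,G^*_\ad) \longrightarrow \Z/\gcd(2,d)\Z, \]
in which the second map is a sum of local maps. If $d$ is odd, there is no obstruction. If $d$ is even, the local map at $w \in S$ is dual to the inclusion $\mu_2 \leq \mu_d$, and so it sends $\pm 1/d$ to $1$. There are $r$ places above $p'$, and $r$ is odd. Thus the two choices of $T$ have different obstructions in $\Z/2\Z$, and one of them is zero.
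\end{proof}

We fix such a $T$ for the rest of the section. For $g \in \Gal(F/\Q)$, set $\eps_g(w) = \eps(w \circ g)$.

\begin{lemma}\label{L:Transport}
A lattice of type $(\iota \circ g,\eps)$ is also a lattice of type $(\iota,\eps_g)$.
\end{lemma}

\begin{proof}
Let $(G,\phi)$ define the lattice, and let $(G',\phi')$ be obtained by base change along $g\colon F \to F$. Since $G^*$ is defined over $\Q$, the group $G'$ is again an inner form of $G^*$. For any embedding $u$ of $F$ in a local field, the base change of $G'$ along $u$ is the base change of $G$ along $u \circ g$. Hence $G'$ has type $(\iota,\eps_g)$. The natural isomorphism $G(\A) \to G'(\A)$ sends $G(F)$ to $G'(F)$, and it sends $\phi(K^S)$ to $\phi'(gK^S) = \phi'(K^S)$. The two sets of data thus define the same lattice.
\end{proof}

\begin{lemma}\label{L:NonComm}
If $g \neq g'$, then the ball quotients defined by lattices of types $(\iota,\eps_g)$ and $(\iota,\eps_{g'})$ are not commensurable.
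\end{lemma}

\begin{proof}
Let $\Gamma \leq G(F)$ and $\Gamma' \leq G'(F)$ be the two lattices, and suppose that the ball quotients are commensurable. Conjugation by an isometry of $\Hy_\C^n$ then gives an isomorphism of real algebraic groups $\theta\colon G_\ad \times_{F,\iota} \R \to G'_\ad \times_{F,\iota} \R$ which takes a finite index subgroup of $\Gamma$ into $\Gamma'$. By the Borel density theorem, the graph of $\theta$ is the Zariski closure of a set of $F$--points. Hence $\theta$ is defined over $F$.

The outer automorphism group of $G^*_\ad$ has order two. It follows that the classes of $G$ and $G'$ in $H^1(F,G^*_\ad)$ either are equal or are exchanged by the diagram automorphism. At a place $w \in S$, this automorphism is the inverse transpose up to an inner automorphism, and it negates the Hasse invariant. We conclude that $\eps_{g'} = \eps_g$ or $\eps_{g'} = -\eps_g$. However, $\eps_g$ is negative only at $w_0 \circ g^{-1}$, and $\eps_{g'}$ is negative only at the different place $w_0 \circ g'^{-1}$. As $\abs{S} \geq 3$, both alternatives are impossible.
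\end{proof}

\subsection{Completing the proof of Theorem \ref{T:Main}}

The last ingredient is Langlands' description of the conjugates of a connected Shimura variety. It was proved in general by Borovoi \cite{Borovoi} and Milne \cite{Milne}; see also \cite[\S 1]{MS}.

\begin{thm}\label{T:BM}
Let $G$ be a simply connected, absolutely almost simple group over a totally real field $F$. Suppose that $G(F \otimes \R)$ is non-compact and that its symmetric space is hermitian. Let $K \leq G(\A_f)$ be a compact open subgroup for which $G(F) \cap K$ is torsion free, and let $X$ be the quotient of the symmetric space by $G(F) \cap K$. For each $\tau \in \Aut(\C)$, there are an inner form $G^\tau$ of $G$ and an inner isomorphism $\phi_\tau\colon G \times \A_f \to G^\tau \times \A_f$ such that:
\begin{itemize}
\item[(1)] For every embedding $u\colon F \to \R$, the real groups $G^\tau \times_{F,\tau \circ u} \R$ and $G \times_{F,u} \R$ are isomorphic.
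\item[(2)] The variety $X^\tau$ is the quotient of the symmetric space of $G^\tau(F \otimes \R)$, with a suitable invariant complex structure, by $G^\tau(F) \cap \phi_\tau(K)$.
\end{itemize}
\end{thm}

\begin{proof}[Proof of Theorem \ref{T:Main}]
By Lemma \ref{L:Exist}, there is a lattice of type $(\iota,\eps)$. Let $(G,\phi,K)$ be its defining data and $X$ the associated ball quotient. Take $\tau \in \Aut(\C)$ and apply Theorem \ref{T:BM}. Since $\phi_\tau$ is inner, $G^\tau$ and $G$ have the same class at each finite place. Together with (1), this shows that $G^\tau$ has type $(\tau \circ \iota,\eps)$. The composite $\phi_\tau\phi$ is inner over $\A_f^S$, so by (2), $X^\tau$ is the quotient of $\Hy_\C^n$ by a lattice of type $(\tau \circ \iota,\eps)$. The choice between the two invariant complex structures on $\Hy_\C^n$ does not affect the metric.

As $F/\Q$ is Galois, we have $\tau \circ \iota = \iota \circ g$ for a unique $g \in \Gal(F/\Q)$. By Lemma \ref{L:Transport}, $X^\tau$ is defined by a lattice of type $(\iota,\eps_g)$. Proposition \ref{P:Iso} and Lemma \ref{L:RepEq} now give parts (1) and (2) of Theorem \ref{T:Main}. Every $g \in \Gal(F/\Q)$ arises from some $\tau$. By Lemma \ref{L:NonComm}, the conjugates of $X$ therefore lie in at least $r \geq j$ commensurability classes.
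\end{proof}

\begin{rem}
The only properties of the compact open subgroup $K^S$ that we used are that it is stable under $\Gal(F/\Q)$ and has a torsion free factor. We can thus replace the level $3$ by $3m$ for any $m$ prime to $T$. In particular, Theorem \ref{T:Main} holds for every member of a tower of finite covers of $X$ whose fundamental groups have trivial intersection.
\end{rem}

\section{Proof of Theorem \ref{T:Gassman}}

Throughout this section, $Q = \PSL(2,\F_{29})$. This simple group is generated by two elements and has exactly two conjugacy classes of subgroups isomorphic to $\Alt(5)$. Scott \cite{Scott} proved that the two classes are $\Z$--equivalent. As in \cite[\S 4.1]{AKMS}, we will pull back products of these subgroups from a power of $Q$. Our task is to find many inequivalent pullbacks within one Galois orbit.

\subsection{Algebraic construction}

Let $\Pi$ be the profinite completion of the fundamental group of a closed orientable surface of genus $g \geq 2$. All homomorphisms of profinite groups are assumed to be continuous.

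\begin{prop}\label{P:Orbit}
Let $\chi\colon \Pi \to \Z_2$ be a surjection onto the $2$--adic integers, and let $\tau_1,\dots,\tau_r$ be automorphisms of $\Pi$ for which the subgroups $\tau_i(\ker \chi)$ are distinct. Then there is an open subgroup $U \leq \Pi$ such that $\tau_1(U),\dots,\tau_r(U)$ are pairwise $\Z$--equivalent and pairwise non-conjugate in $\Pi$.
\end{prop}

For a power $m$ of $2$, let $A$ be the kernel of $\chi$ modulo $m$. We choose $m \geq 4$ so large that the subgroups $\tau_i(A)$ are distinct and
\begin{equation}\label{E:Size}
r^2 m^{2g} 2^{-m/2} < 1.
\end{equation}
Let $N \leq A$ be the kernel of the map from $\Pi$ to its abelianization modulo $m$. It is a characteristic subgroup of $\Pi$ of index $m^{2g}$. We denote by $\Omega$ the finite set of open normal subgroups $J \leq N$ with $N/J \cong Q$.

\begin{lemma}\label{L:Normalizer}
Some $J_0 \in \Omega$ has normalizer $A$ in $\Pi$.
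\end{lemma}

\begin{proof}
The reduction of $\chi$ modulo $m$ lifts to a primitive integral cohomology class, and the mapping class group is transitive on such classes. We can therefore choose standard generators $a_1,b_1,\dots,a_g,b_g$ so that, modulo $m$, $\chi$ is $1$ on $a_1$ and $0$ on the others. Map the surface group onto the free group on $x,y$ by sending $a_1$ to $x$, $a_2$ to $y$, and the remaining generators to $1$. For $t \in \Z$, set $y_t = x^t y x^{-t}$. The subgroup of the free group corresponding to $A$ has the free basis $x^m,y_0,\dots,y_{m-1}$. Send $y_0,y_1$ to a pair of generators of $Q$ and the other basis elements to $1$. This defines a surjection $A \to Q$, whose kernel we call $B$.

The element $y_t$ has non-trivial image in $Q$ exactly when $t \equiv 0,1 \bmod m$. No non-trivial translation of $\Z/m\Z$ preserves $\set{0,1}$, and $\Pi/A$ is generated by $a_1$. Hence the normalizer of $B$ in $\Pi$ is $A$.

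Since $A/N$ is abelian and $Q$ is perfect, $N$ maps onto $A/B$. Thus $J_0 = B \cap N$ belongs to $\Omega$, and $A/J_0 = (N/J_0) \times (B/J_0)$. As $Q$ has trivial center, $B$ is the centralizer of $N/J_0$ in $A$. Both $A$ and $N$ are normal in $\Pi$, so an element of $\Pi$ normalizes $J_0$ if and only if it normalizes $B$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:Orbit}]
A \textbf{labeling} $\lambda$ is a choice, for each $J \in \Omega$, of one of the two conjugacy classes of subgroups of $N/J$ isomorphic to $\Alt(5)$. By a lemma of P.~Hall \cite{Hall}, the map $N \to \prod_{J \in \Omega} N/J$ is surjective. Let $U_\lambda$ be the preimage of a product of subgroups from the chosen classes. The $N$--conjugacy class of $U_\lambda$ determines $\lambda$ and is determined by it. Taking tensor products of Scott's isomorphisms and inducing from $N$ to $\Pi$, we see that all of the subgroups $U_\lambda$ are $\Z$--equivalent in $\Pi$.

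Any automorphism $\alpha$ of $\Pi$ permutes $\Omega$ and the set of labelings, and $\alpha(U_\lambda)$ is conjugate in $N$ to $U_{\alpha\lambda}$. Conjugation by an element of $N$ fixes every labeling. It therefore suffices to find a labeling that is fixed by none of the automorphisms
\[ \alpha = \tau_{i'}^{-1} \circ c_h \circ \tau_i, \qquad i \neq i', \]
where $c_h$ is conjugation by $h$ and $h$ runs over coset representatives for $\Pi/N$. There are fewer than $r^2m^{2g}$ of these.

By Lemma \ref{L:Normalizer}, $J_0$ has $m$ conjugates in $\Pi$, and each has normalizer $A$. Their images under $\alpha$ have normalizer $\tau_{i'}^{-1}\tau_i(A) \neq A$. Thus $\alpha$ moves at least $m$ points of $\Omega$, and so has at most $\abs{\Omega} - m/2$ cycles on $\Omega$. A labeling fixed by $\alpha$ is determined by its value at one point of each cycle. Consequently, the proportion of labelings fixed by $\alpha$ is at most $2^{-m/2}$. By \eqref{E:Size}, some labeling $\lambda$ is fixed by no $\alpha$, and we take $U = U_\lambda$.
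\end{proof}

\subsection{Completing the proof of Theorem \ref{T:Gassman}}

We are free to replace $Y$ by a finite cover, since $\Z$--equivalence is preserved by induction. We can thus assume that $\Gamma = \pi_1(Y)$ maps onto a free group of rank two. Then $H^1(Y,\R)$ contains a plane on which the cup product vanishes. By Catanese's isotropic subspace theorem \cite{Catanese}, there is a surjective morphism $Y \to C$ with connected fibers, where $C$ is a smooth projective curve of genus $g \geq 2$. The induced map $\Gamma \to \pi_1(C)$ is onto. Let $\Pi$ be the profinite completion of $\pi_1(C)$.

Choose a finitely generated field $k \subset \C$ over which $Y$, $C$, this morphism, and a base point are defined. The group $\Aut(\C/k)$ acts through $\Gal(\overline{k}/k)$ on the \'etale fundamental groups $\widehat{\Gamma}$ and $\Pi$, and the surjection $\widehat{\Gamma} \to \Pi$ is equivariant. Open subgroups of $\widehat{\Gamma}$ in the same orbit correspond to conjugate covers of $Y$.

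We claim that some line in $\Hom(\Pi,\Q_2)$ has infinite orbit. Otherwise, an open subgroup of $\Gal(\overline{k}/k)$ would fix the lines through the vectors of a basis and through their sum, and so would act by scalars. By Faltings' theorem for finitely generated fields \cite[Ch.~VI]{FW}, the commutant of an open subgroup is spanned by endomorphisms of the Jacobian of $C$. The endomorphism ring of the Jacobian would then have rank $4g^2$. This is impossible, as the rank is at most $2g^2$ in characteristic zero.

Let $\chi\colon \Pi \to \Z_2$ be a surjection spanning such a line, so that $\ker \chi$ has infinite orbit. Let $\Comm(\Gamma)$ be the commensurator of $\Gamma$ in the full isometry group of complex hyperbolic space. Since $\Gamma$ is non-arithmetic, $c = [\Comm(\Gamma):\Gamma]$ is finite by Margulis \cite{Margulis}. Set $r = cj$, and choose $\tau_1,\dots,\tau_r \in \Aut(\C/k)$ for which the subgroups $\tau_i(\ker \chi)$ are distinct. Take $U$ from Proposition \ref{P:Orbit}, and let $\Delta_i$ be the preimage of $\tau_i(U)$ in $\Gamma$. The subgroups $\Delta_i$ are pairwise $\Z$--equivalent and pairwise non-conjugate in $\Gamma$, and the corresponding covers of $Y$ are conjugate varieties.

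Finally, if $\Delta_i \cong \Delta_{i'}$, then Mostow rigidity \cite{Mostow} provides an isometry $\beta$ with $\beta\Delta_i\beta^{-1} = \Delta_{i'}$. This isometry lies in $\Comm(\Gamma)$, and for fixed $i$, the coset $\Gamma\beta$ determines $i'$. Hence each isomorphism class contains at most $c$ of the $r = cj$ groups $\Delta_i$. We can therefore select $j$ of them that are pairwise non-isomorphic, and the associated covers satisfy (1), (2), and (3). \qed

\end{document}
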